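# Lipschitz transport from the free field to the $P(\varphi)_2$ and $\varphi^4_3$ measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide whether the $P(\varphi)_2$ and $\varphi^4_3$ measures on the torus are Lipschitz images of the Gaussian free field in the Cameron–Martin norm, uniformly in the ultraviolet cutoff. In two dimensions they are, for every polynomial and every coupling. The proof rests on a dimension-free transport theorem for perturbations with unbounded gradient. In three dimensions no such maps exist. There we find the exact threshold: the Poincaré inequality holds with the $H^{-1}$-norm of the gradient, weighted by $w_j$ on the $j$-th dyadic shell, if and only if $\sum_j1/w_j<\infty$.

**MSC 2020:** 81T08, 49Q22, 60H17, 60E15

## 1 Introduction

The measures studied in this paper live on the torus $\mathbb T^d$, $d=2,3$, and have the formal expression
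$$\nu(du)\propto\exp\Big\{-\int_{\mathbb T^d}\big(P(u)+\text{counterterms}\big)\,dx\Big\}\,\mu(du).$$
Here $P$ is a polynomial and $\mu$ is the Gaussian free field, with covariance $(1-\Delta)^{-1}$ and Cameron–Martin space $H^1$. For a convex interaction, Caffarelli's theorem [Ca00] and its Wiener space version [FU04] give a map from $\mu$ to $\nu$ which contracts $H^1$-distances. Such a map carries Gaussian isoperimetry, and everything that follows from it, over to $\nu$. The counterterms, however, leave the Hessian of the interaction with no lower bound. We ask whether a Lipschitz map survives renormalization.

We begin with $d=2$. Let $P$ have even degree $r\ge4$ and positive leading coefficient. Let $\Pi_M$ be the projection onto the Fourier modes $|k|\le M$, and equip its range $E_M$ with the $H^1$ inner product. Then $\mu_M=(\Pi_M)_\#\mu$ is the standard Gaussian measure of $E_M$. Set
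$$V_M(u)=\int_{\mathbb T^2}:\!P(\Pi_Mu)\!:dx,\qquad \nu_M\propto e^{-V_M}\mu_M .$$
The $P(\varphi)_2$ measure $\nu$ is the limit of $\nu_M$.

**Theorem 1.1.** *There is $L=L(P)<\infty$ such that for every $M\geq1$ there is a map $T_M:E_M\to E_M$ with $(T_M)_\#\mu_M=\nu_M$ and*
$$\|T_M(u)-T_M(u')\|_{H^1}\le L\|u-u'\|_{H^1}\qquad\text{for all }u,u'\in E_M.$$

No smallness, symmetry or correlation inequality is assumed. Write $\mathcal I$ for the Gaussian isoperimetric profile.

**Corollary 1.2.** *For every $P(\varphi)_2$ measure $\nu$ and every cylindrical $F$,*
$$\operatorname{Ent}_\nu F^2\le2L^2\,\mathbb E_\nu\|DF\|_{H^{-1}}^2 .$$
*If $0\le F\le1$, then also $\mathcal I(\mathbb E_\nu F)\le\mathbb E_\nu\big(\mathcal I(F)^2+L^2\|DF\|_{H^{-1}}^2\big)^{1/2}$.*

Lipschitz transport to interacting fields was taken up by Shenfeld [Sh24]; see also [BBD24]. That approach uses the multiscale Bakry–Émery criterion, which was verified for sine-Gordon in [BB21] and, through correlation inequalities, for $\varphi^4_2$ and $\varphi^4_3$ in [BD24]. It measures the interacting field in $L^2$, and the resulting log-Sobolev inequalities contain $\|DF\|_{L^2}$, a full derivative more than for the free field. Kunick and Tsatsoulis [KT22] proved a Poincaré inequality for $\varphi^4_2$ with $\|DF\|_{H^{-\kappa}}$, for $\kappa<1$ and large mass. The perturbation theory of [AS94] does not reach Corollary 1.2, because it needs exponential moments of the squared gradient of the interaction.

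In three dimensions the answer changes. Let $\pi_j$ be the projection onto the modes $2^j\le|k|<2^{j+1}$, with $k=0$ included in $\pi_0$. For weights $w_j\ge1$ define
$$\mathcal E_w(F)=\sum_{j\ge0}w_j\,4^{-j}\,\mathbb E_\nu\|\pi_jDF\|_{L^2}^2 .$$
For $w\equiv1$ this is comparable to the Cameron–Martin form $\mathbb E_\nu\|DF\|_{H^{-1}}^2$.

**Theorem 1.3.** *Let $\nu$ be the $\varphi^4_3$ measure on $\mathbb T^3$, with any positive coupling and any mass.*

*(i) There is $C<\infty$ such that for every cylindrical $F$,*
$$(\operatorname{Var}_\nu F)^{1/2}\le C\sum_{j\ge0}2^{-j}\big(\mathbb E_\nu\|\pi_jDF\|_{L^2}^2\big)^{1/2}.$$
*In particular, $\operatorname{Var}_\nu F\le C^2\big(\sum_j1/w_j\big)\mathcal E_w(F)$.*

*(ii) Suppose $\sum_j1/w_j=\infty$. For every trigonometric polynomial $g$ there are cylindrical $F_n$, depending only on the modes $|k|\ge n$, such that*
$$F_n\to u(g)\ \text{ in }L^2(\nu),\qquad \mathcal E_w(F_n)\to0 .$$
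*Consequently $\mathcal E_w$ satisfies no Poincaré inequality and is not closable.*

Thus the Poincaré inequality holds with $H^{-\kappa}$ for all $\kappa<1$. With the multiplier $|k|^{-2}(\log|k|)^\beta$ it holds exactly when $\beta>1$.

**Corollary 1.4.** *Let $T_n$ be $L_n$-Lipschitz maps from Euclidean spaces to $H^1(\mathbb T^3)$. If the images of the standard Gaussian measures under $T_n$ converge to the $\varphi^4_3$ measure in the sense of finite-dimensional distributions, then $L_n\to\infty$.*

For Theorem 1.1 we split the interaction into a semiconvex part and a remainder. The remainder has unbounded gradient, but it is large only far out in the tail of the measure. There the density falls so steeply that a short displacement compensates for it.

Theorem 1.3 is proved through the Langevin dynamics. We use the transformation of Jagannath and Perkowski [JP23]. Moments of the linearized flow come from the stopping time argument of [CLL13], as adapted to $\varphi^4_2$ in [KT22]; see [DHYZ25] for a version in three dimensions. Part (ii) uses a cubic statistic of the field. Hairer used statistics of this kind to show that $\varphi^4_3$ is singular with respect to the free field and to its own smooth shifts; see also [BG21, HKN24]. We need a version confined to a single dyadic shell.

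**Remark 1.5.** All constants refer to a fixed torus. Theorem 1.1 is uniform in the cutoff, which is exactly the property that Corollary 1.4 excludes in $d=3$. We do not claim that the maps $T_M$ converge.

### 1.1 Notation

The torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carries normalized Lebesgue measure, $u(g)=\int ug$, and $\langle k\rangle^2=1+|k|^2$. A functional is *cylindrical* if it is a bounded smooth function, with bounded gradient, of finitely many Fourier modes. Its $L^2$-gradient is $DF$.

We write $\|\cdot\|_{\alpha,p}$ for the norm of $B^\alpha_{p,\infty}$ and $\|\cdot\|_\alpha$ for that of $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$. Bony's decomposition is $fg=f\prec g+f\circ g+f\succ g$. The standard Gaussian measure on $\mathbb R^n$ is $\gamma$.

### 1.2 Outline

Section 2 states the known results that we use. Section 3 contains the main steps and the proof of Theorem 1.1. Section 4 derives the other results of the introduction. The remaining proofs are in Section 5 and the appendices.

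## 2 General framework

### 2.1 Two dimensions

We use two transport theorems on $\mathbb R^n$.

* **(T1)** [Ca00] If $U$ is smooth and $\nabla^2U\ge-\frac34$, the Brenier map from $\gamma$ to $\rho\propto e^{-U}\gamma$ is $2$-Lipschitz. It is smooth by interior regularity for the Monge–Ampère equation.
* **(T2)** [FMS24] If $W$ is Lipschitz, then $\rho\propto e^W\gamma$ is the image of $\gamma$ under a map whose Lipschitz constant depends only on that of $W$.

We also use Nelson's estimates [Si74, Chapter V]. For some $\alpha>0$, all $N\le M$ and all $p<\infty$,
$$\|V_M-V_N\|_{L^2(\mu)}\le CN^{-2\alpha},\qquad \sup_M\|e^{-V_M}\|_{L^p(\mu)}<\infty .\tag{2.1}$$

### 2.2 Three dimensions

Fix a coupling $\lambda>0$ and a mass parameter $c\in\mathbb R$. We normalize the field so that $\lambda$ multiplies the noise. Let $\mathscr L=\partial_t-\Delta+1$, and let $\xi_\delta$ be space-time white noise mollified in space at scale $\delta$. Consider
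$$\mathscr Lu=-u^3+(3a-9b+c)u+\sqrt{2\lambda}\,\xi_\delta,\qquad u(0)=f.\tag{2.2}$$
Let $Z,\bar Y,X$ be the stationary solutions of
$$\mathscr LZ=\sqrt{2\lambda}\,\xi_\delta,\qquad \mathscr L\bar Y=Z_2:=Z^2-a,\qquad \mathscr LX=Z_3:=Z^3-3aZ .$$
The constants are $a=\mathbb EZ^2$ and $b=\mathbb E[\bar YZ_2]$. We suppress $\delta$ from the notation.

**Proposition 2.1** ([CC18, MWX17, JP23]). *Fix a small $\varepsilon>0$. Let $K$ be $2$ plus the supremum over $t\in[-1,1]$ of the sum of*
$$\|Z\|_{-\frac12-\varepsilon},\quad\|Z_2\|_{-1-\varepsilon},\quad\|\bar Y\|_{1-\varepsilon},\quad\|X\|_{\frac12-\varepsilon},\quad\|X\circ Z\|_{-\varepsilon},$$
$$\|\bar Y\circ Z_2-b\|_{-\varepsilon},\quad\||\nabla\bar Y|^2-b\|_{-\varepsilon},\quad\|X\circ Z_2-3bZ\|_{-\frac12-\varepsilon},$$
*plus the $C^{1/4-\varepsilon}([-1,1];L^\infty)$-norms of $X$ and $\bar Y$. Then all moments of $K$ are bounded uniformly in $\delta$. The listed objects converge in these norms as $\delta\to0$.*

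We write $A\lesssim_KB$ for $A\le CK^CB$, with $C$ deterministic and independent of $\delta$ and $f$. For a stationary field $A$ set $\mathsf S_A(k)=\mathbb E|\hat A(t,k)|^2$. Wick's formula gives
$$\mathsf S_Z(k)\le C\langle k\rangle^{-2},\qquad\mathsf S_{Z_2}(k)\le C\langle k\rangle^{-1},\qquad\mathsf S_{\bar Y}(k)\le C\langle k\rangle^{-5}.\tag{2.3}$$

**Proposition 2.2.** *For $f\in\mathcal C^{-3/5}$, the solutions of (2.2) converge in probability as $\delta\to0$ to a global Markov process [Ha14, CC18, MW17]. The $\varphi^4_3$ measure $\nu$ is invariant for its semigroup $\mathcal P_t$ [HMt18]. There is $t_*\geq1$ such that*
$$\sup_f|\mathcal P_{t_*}F(f)-\mathbb E_\nu F|\le\tfrac14\|F\|_\infty$$
*for all bounded measurable $F$ [HS22, HM18, MW17].*

## 3 Strategy of the proof

Theorem 1.1 follows from two propositions. The first has nothing to do with field theory.

**Proposition 3.1.** *For every $m\geq1$ there is $L(m)<\infty$ with the following property. Let $U,W,S$ be smooth functions on $\mathbb R^n$, and let $\rho_0\propto e^{-U}\gamma$. Suppose that*
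$$\nabla^2U\ge-\tfrac34,\quad S\ge0,\quad|\nabla S|\le1,\quad\int S\,d\rho_0\le m,\quad|W|+|\nabla W|\le m\sqrt{1+S}.\tag{3.1}$$
*Then $\rho\propto e^W\rho_0$ is the image of $\gamma$ under an $L(m)$-Lipschitz map.*

**Proposition 3.2.** *There is $m=m(P)$ such that for every $M$ one can write $V_M=U-W$ on $E_M$, where $U$, $W$ and some $S$ are smooth and satisfy (3.1).*

*Proof of Theorem 1.1.* We have $\nu_M\propto e^We^{-U}\mu_M$, so Proposition 3.1 applies on $E_M$. ∎

### 3.1 Transport for unbounded perturbations

Proposition 3.1 is the central step, so we prove it now. The idea is to rearrange mass along the flow lines of a vector field along which the Gaussian measure decays at rate $S$.

*Proof of Proposition 3.1.*

**Step 1: reduction to $\rho_0=\gamma$.** Let $T_0$ be the map from (T1). Then $\rho$ is the image under $T_0$ of the measure proportional to $e^{W\circ T_0}\gamma$. Replace $W$ by $W\circ T_0$ and $S$ by $\frac12(S\circ T_0-\int S\,d\rho_0)$. We may thus assume that $\rho_0=\gamma$ and
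$$\int S\,d\gamma=0,\qquad S\ge-m,\qquad|\nabla S|\le1,\qquad|W|+|\nabla W|\le C_m\sqrt{1+|S|}.$$

Let $s_0$ be a large constant, depending only on $m$. Constants written $C_m$ do not depend on $s_0$. Fix a smooth $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. Put
$$W_1=\eta(S-s_0)W,\qquad W_0=W-W_1 .$$
The Lipschitz constant of $W_0$ depends only on $m$ and $s_0$.

**Step 2: the flow.** Let $O_t$ be the Ornstein–Uhlenbeck semigroup and set $\mathbf n=\int_0^\infty\nabla O_tS\,dt$. Mehler's formula gives
$$|\nabla O_tS|\le e^{-t},\qquad\|\nabla^2O_tS\|_{\rm op}\le e^{-2t}(1-e^{-2t})^{-1/2}.$$
Since $S$ has mean zero, it follows that
$$|\mathbf n|\le1,\qquad\|\nabla\mathbf n\|_{\rm op}\le1,\qquad x\cdot\mathbf n-\operatorname{div}\mathbf n=S .$$
The field $\mathbf n$ is smooth by elliptic regularity. Let $\Phi_t$ be its flow and put $A_t(x)=\int_0^tS(\Phi_\sigma x)\,d\sigma$. Writing $\gamma$ also for the Gaussian density, Liouville's formula reads
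$$\gamma(\Phi_tx)\det\nabla\Phi_t(x)=e^{-A_t(x)}\gamma(x).\tag{3.2}$$

**Step 3: the rearrangement.** Set $\ell(t,x)=W_1(\Phi_tx)-A_t(x)$. Let $s=S(x)>s_0-4$ and $|t|\le2$. Then $|S(\Phi_tx)-s|\le2$ and $\|\nabla\Phi_t\|_{\rm op}\le e^2$. If $s_0$ is large, this gives
$$-2s\le\partial_t\ell\le-\tfrac s2,\qquad|W_1(\Phi_tx)|+|\nabla_x\ell|\le C_m\sqrt s,\qquad|\nabla_xA_t|\le2e^2.\tag{3.3}$$
For such $x$, define $\theta(x)\in[-1,1]$ by
$$\int_0^1e^{\ell(\theta+t,x)}\,dt=\int_0^1e^{-A_t(x)}\,dt .\tag{3.4}$$
By (3.3), the logarithm of the left side has $\theta$-derivative at most $-s/2$. At $\theta=0$ it differs from the logarithm of the right side by at most $C_m\sqrt s$. The $x$-gradients of both logarithms are at most $C_m\sqrt s$. Hence (3.4) has a unique solution, which is smooth and satisfies
$$|\theta|+|\nabla\theta|\le C_ms^{-1/2}\le\tfrac12 .$$
If $S(x)\le s_0-1$, then $W_1(\Phi_tx)=0$ for $t\in[0,1]$, and so $\theta(x)=0$. We can therefore extend $\theta$ by zero to a smooth function on $\mathbb R^n$.

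Let $\Psi(x)=\Phi_{\theta(x)}(x)$. This map is $3$-Lipschitz. It is bijective, because $\tau\mapsto\theta(\Phi_{-\tau}y)$ is a contraction for each $y$. Since $\mathbf n\circ\Phi_t=\nabla\Phi_t\,\mathbf n$, we have $\nabla\Psi=(\nabla\Phi_t)|_{t=\theta}\,(I+\mathbf n\otimes\nabla\theta)$. By (3.2), $e^{W_1}\gamma$ is the image under $\Psi$ of $\varrho\gamma$, where
$$\varrho(x)=e^{\ell(\theta(x),x)}\big(1+\mathbf n\cdot\nabla\theta(x)\big).$$

**Step 4: $\log\varrho$ is Lipschitz.** We have $\varrho=1$ on $\{S<s_0-1\}$. For $S(x)>s_0-4$, write (3.4) at the point $\Phi_\sigma x$ and multiply by $e^{-A_\sigma(x)}$. This gives
$$\int_{\sigma+\theta(\Phi_\sigma x)}^{\sigma+\theta(\Phi_\sigma x)+1}e^{\ell(t,x)}dt=\int_\sigma^{\sigma+1}e^{-A_t(x)}dt .$$
Differentiating at $\sigma=0$, we obtain
$$\varrho(x)=\frac{1-e^{-A_1(x)}}{1-e^{\ell(\theta(x)+1,x)-\ell(\theta(x),x)}} .$$
By (3.3), both exponents are at most $-s/2$ and have gradients at most $C_ms$. Hence $|\nabla\log\varrho|\le C_mse^{-s/2}\le1$.

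It follows that $e^W\gamma$ is the image under $\Psi$ of $e^{W_0\circ\Psi+\log\varrho}\gamma$. The Lipschitz constant of this exponent depends only on $m$, so (T2) completes the proof. ∎

### 3.2 The linearized dynamics in three dimensions

Let $f$ be continuous. Let $J_{s,t}$ be the solution operator of the linearization of (2.2),
$$\mathscr LJ=(-3u^2+3a-9b+c)J .$$
We write $J_t=J_{0,t}$, and $\|\cdot\|$ for the operator norm on $L^2$. Set $D_j=1-e^{4^{-j}\Delta}$. The following bounds are pathwise.

**Proposition 3.3.** *There are a deterministic $C_*\geq1$ and a time $t_0=(CK^C)^{-1}$ such that $\|J_t\|\le C_*$ for $t\le t_0$. Moreover, for $j\ge1$ and $0<t\le1$,*
$$\|\pi_jJ_t\|\lesssim_K\Big(\min\{1,(4^jt)^{-5/8}\}+t^{-3/10}\big(2^{-j}+\|D_j\bar Y(t)\|_{L^6}\big)\Big)\sup_{s\le1}\|J_s\| .$$

Iterating the first bound gives only $e^{CK^C}$, which is not integrable. Since the bound is uniform in $f$, we can instead restart at stopping times, as in [CLL13, KT22].

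**Proposition 3.4.** *Uniformly in $\delta$ and $j\geq0$,*
$$\int_0^{t_*}\sup_f\mathbb E\|\pi_jJ_t\|^2\,dt\le C4^{-j}.$$

*Proof.* Put $\tau_0=0$ and $\tau_{k+1}=\inf\{t>\tau_k:\|J_{\tau_k,t}\|\ge2C_*\}$. By Proposition 3.3, for every initial condition and every $R>0$,
$$\mathbb Ee^{-R\tau_1}\le\epsilon(R):=\sup_\delta\mathbb Ee^{-Rt_0},$$
and $\epsilon(R)\to0$ as $R\to\infty$. The strong Markov property gives $\mathbb P(\tau_k\le t_*)\le e^{Rt_*}\epsilon(R)^k$. On $\{\tau_{k+1}>t_*\}$ we have $\sup_{t\le t_*}\|J_t\|\le(2C_*)^{k+1}$. Choosing $R$ large, we obtain for every $p<\infty$
$$\sup_{\delta,f}\mathbb E\sup_{t\le t_*}\|J_t\|^p<\infty.\tag{3.5}$$
This settles $j=0$.

By (2.3), $\mathbb E|D_j\bar Y(t,x)|^2\le C4^{-j}$. By Gaussian hypercontractivity, all moments of $2^j\|D_j\bar Y(t)\|_{L^6}$ are bounded. Proposition 3.3, (3.5) and Hölder's inequality now give, for $t\le1$,
$$\sup_f\mathbb E\|\pi_jJ_t\|^2\le C\min\{1,(4^jt)^{-5/4}\}+C4^{-j}t^{-3/5}.$$
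The right side has integral at most $C4^{-j}$ over $[0,1]$. For $t\in[1,t_*]$, write $J_t=J_{t-1,t}J_{t-1}$. The Markov property, the last bound at time $1$ and (3.5) give $\mathbb E\|\pi_jJ_t\|^2\le C4^{-j}$. ∎

### 3.3 Reading the field from one shell

Fix a smooth $\chi\ge0$, not identically zero, with support in $(1,2)$. For a distribution $u$, let $u_{(j)}$ have Fourier coefficients $\chi(2^{-j}|k|)\hat u(k)$. For a trigonometric polynomial $g$ and $j\geq1$, set
$$G_j(u)=\int g\,u_{(j)}^3\,dx .$$
This functional depends only on $\pi_ju$.

**Proposition 3.5.** *There is $\kappa>0$ with the following property. One can realize $u\sim\nu$ together with independent centred variables $I_j$ of bounded variance, such that*
$$G_j(u)-I_j\to-9\kappa\,u(g)\quad\text{in }L^2.$$
*Moreover, $\mathbb E_\nu\|DG_j\|_{L^2}^2\le C4^j$.*

Each shell thus provides a noisy measurement of $u(g)$ at bounded Cameron–Martin cost.

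## 4 Functional inequalities

*Proof of Corollary 1.2.* The gradient of $F\circ T_M$ in $E_M$ has norm at most $L\|DF\|_{H^{-1}}\circ T_M$. Apply the Gaussian inequalities of Gross and Bobkov [BGL14] to $F\circ T_M$. Then let $M\to\infty$, using that $e^{-V_M}$ converges in $L^1(\mu)$ by (2.1). ∎

*Proof of Theorem 1.3.* (i) Fix $\delta>0$ and $f$. For $s>0$ the solution $u(s)$ is continuous. Mollification is a contraction on $L^2$, so the Clark–Ocone formula gives
$$\operatorname{Var}F(u(t_*))\le2\lambda\int_0^{t_*}\mathbb E\Big\|\mathbb E\big[J_{s,t_*}^*DF(u(t_*))\,\big|\,\mathcal F_s\big]\Big\|_{L^2}^2ds,$$
where $(\mathcal F_s)$ is the filtration of the noise. Write $DF=\sum_j\pi_jDF$. By the conditional Cauchy–Schwarz inequality and the Markov property,
$$\big\|\mathbb E[J_{s,t_*}^*\pi_jDF\,|\,\mathcal F_s]\big\|_{L^2}^2\le\sup_{f'}\mathbb E\|\pi_jJ_{t_*-s}\|^2\ \mathbb E\big[\|\pi_jDF\|_{L^2}^2\,\big|\,\mathcal F_s\big].$$
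Apply Minkowski's inequality and Proposition 3.4, and let $\delta\to0$. We get
$$\big(\mathcal P_{t_*}F^2-(\mathcal P_{t_*}F)^2\big)^{1/2}\le C\sum_j2^{-j}\big(\mathcal P_{t_*}\|\pi_jDF\|_{L^2}^2\big)^{1/2}.\tag{4.1}$$
The operator $\mathcal P_{t_*}-\mathbb E_\nu$ has norm at most $2$ on $L^1(\nu)$ and at most $\frac14$ on $L^\infty(\nu)$. By interpolation, $\operatorname{Var}_\nu\mathcal P_{t_*}F\le\frac12\operatorname{Var}_\nu F$. So the squared $L^2(\nu)$-norm of the left side of (4.1) is at least $\frac12\operatorname{Var}_\nu F$. Taking $L^2(\nu)$-norms in (4.1) proves the first inequality. The second follows by Cauchy–Schwarz.

(ii) For each $n$ choose $n'$ such that $\Sigma_n=\sum_{j=n}^{n'}1/w_j\ge n$. Put
$$\beta_j=\frac1{w_j\Sigma_n},\qquad F_n=-\frac1{9\kappa}\sum_{j=n}^{n'}\beta_jG_j .$$
Then $\sum\beta_j=1$ and $\sum\beta_j^2\le\sum w_j\beta_j^2=1/\Sigma_n$. Proposition 3.5 gives $F_n\to u(g)$ in $L^2(\nu)$. Since $DG_j$ lies in the range of $\pi_j$, it also gives $\mathcal E_w(F_n)\le C/\Sigma_n$.

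The $F_n$ are polynomials in finitely many modes, and these modes have moments of all orders by (5.2) below. Multiplying $F_n$ by a smooth cutoff in these modes makes it cylindrical and preserves both limits.

By (5.2), $u$ is the sum of a free field and a continuous function. Hence $u$ is not deterministic, and $\operatorname{Var}_\nu u(g)>0$ for some $g$. This rules out a Poincaré inequality. For $g\ne0$, the sequence $F_n-u(g)$, cut off in the same way, tends to zero in $L^2(\nu)$ and is $\mathcal E_w$-Cauchy. Its energy tends to $\mathcal E_w(u(g))>0$, so the form is not closable. ∎

*Proof of Corollary 1.4.* Suppose $L_n\le L$ along a subsequence. The Gaussian Poincaré inequality for $F\circ T_n$ passes to the limit and gives $\operatorname{Var}_\nu F\le L^2\mathbb E_\nu\|DF\|^2_{H^{-1}}$ for cylindrical $F$. This contradicts Theorem 1.3(ii) with $w\equiv1$. ∎

## 5 Proof of intermediate statements

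*Proof of Proposition 3.2.* Gradients and distances refer to $E_M$, and constants do not depend on $M$.

**Step 1: distance to a good set.** If $G$ is a polynomial of degree at most $r$, its Hermite expansion gives $\mathbb E\|\nabla^kG\|_{\rm HS}^2\le r^k\mathbb EG^2$. Let $\mathcal A$ be the set of $u\in E_M$ such that
$$\|\nabla^k(V_M-V_N)(u)\|_{\rm HS}\le C_0N^{-\alpha}\quad\text{for all }2\le k\le r\text{ and all dyadic }N\le M .$$
By (2.1) and Chebyshev's inequality, $\mu_M(\mathcal A)\ge\frac12$ if $C_0$ is large.

Let $d$ be the distance to $\mathcal A$. Apply Lasry–Lions regularization [LL86] to $d$, mollify, and add a constant. This gives a smooth $S$ such that
$$d+1\le S\le d+3,\qquad|\nabla S|\le1,\qquad\|\nabla^2S\|_{\rm op}\le C,$$
with $C$ independent of the dimension. Taylor expansion around a nearest point of $\mathcal A$ yields
$$\|\nabla^2(V_M-V_N)\|_{\rm op}\le CN^{-\alpha}S^r\qquad\text{for dyadic }N\le M.\tag{5.1}$$

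**Step 2: convexity at a fixed cutoff.** We have $V_N(u)=\int P_N(\Pi_Nu)$. The polynomial $P_N$ has the same leading term as $P$, and its other coefficients are at most $C\log^C(2N)$. Let $\Lambda=1+2\sup(P_N'')_-$. Choose $R\ge1$ such that $P_N''(z)\ge\Lambda$ for $|z|\ge R$. Both $\Lambda$ and $R$ can be bounded by $C\log^C(2N)$. Define
$$q_N(z)=-\Lambda R^2\cos(z/R),\qquad Q_N(u)=\int q_N(\Pi_Nu)\,dx .$$
Then $q_N''\ge\Lambda/2$ on $[-R,R]$, and $q_N''\ge-\Lambda$ everywhere. Therefore
$$V_N+Q_N\text{ is convex},\qquad|Q_N|+|\nabla Q_N|\le C\log^C(2N).$$

**Step 3: a cutoff depending on $S$.** Choose a smooth partition of unity $(\eta_j)_{j\ge j_0}$ on $[0,\infty)$ with $|\eta_j'|+|\eta_j''|\le C2^{-j}$. We take $\eta_{j_0}$ supported in $[0,2^{j_0+1}]$, and $\eta_j$ supported in $[2^{j-1},2^{j+1}]$ for $j>j_0$. Fix an integer $l\ge(r+1)/\alpha$ and set
$$N_j=\min\{2^{lj},M\},\qquad W=\sum_{j\ge j_0}\eta_j(S)\,Q_{N_j},\qquad U=V_M+W .$$
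Where $\eta_j(S)\neq0$, Step 2 and (5.1) give $\nabla^2(V_M+Q_{N_j})\ge-C2^{-j}$. The terms of $\nabla^2W$ in which $\eta_j(S)$ is differentiated have norm at most $C2^{-j}j^C$. Hence
$$\nabla^2U\ge-C\sum_{j\ge j_0}2^{-j}j^C\ge-\tfrac34$$
for a large $j_0$ that depends only on $P$. With this choice, $|W|+|\nabla W|\le C\log^C(2+S)$.

It remains to bound $\int S\,d\rho_0$. Gaussian concentration gives $\mu_M(d>t)\le e^{-t^2/2}$. By (2.1) and Hölder's inequality, $\int Se^{-U}d\mu_M\le C$. By Jensen's inequality, $\int e^{-U}d\mu_M\ge1/C$. This proves (3.1). ∎

*Proof of Proposition 3.3.* We use the notation of the appendices with $p=2$. Let $\zeta(t)=h(t)J_tg$ with $\|g\|_{L^2}=1$. It solves (A.3), whose coefficients are bounded for fixed $\delta$ and $f$.

Let $\bar\zeta$ solve (A.3) without the term $-3v^2\zeta$, with initial value $|\zeta(0)|$. The comparison principle gives $|\zeta|\le\bar\zeta$. By Lemma B.2,
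$$\tau^{1/2}\|\psi\bar\zeta(\tau)\|_{[\tau],2}\lesssim_K\|\bar\zeta(\tau)\|_{[\tau],2}.$$
So Lemma B.1 on $[0,t_0]$ gives $|||\bar\zeta|||\le C+CK^Ct_0^{1/5}|||\bar\zeta|||$. For $t_0=(CK^C)^{-1}$ with $C$ large, the last term can be absorbed. Since $e^{-3}\le h\le e^3$, the first assertion follows.

Next apply Lemma B.1 to $\zeta$ itself on $[t-\vartheta,t]$, with $\vartheta=\min\{t/2,t_0\}$. On this interval $\|v\|_{L^\infty}^2\lesssim_Kt^{-1}$, and we treat $-3v^2\zeta$ as the source term $f_0$. The same absorption gives
$$\|\zeta(t)\|_{[t],2}\lesssim_K\sup_{s\le1}\|J_s\| .$$

For $j\ge1$ we have $\|\pi_j\phi\|_{L^2}\le C\|D_j\phi\|_{L^2}$. Let $p_j$ be the kernel of $e^{4^{-j}\Delta}$ and write $\delta_y\phi=\phi(\cdot+y)-\phi$. Then
$$D_j(h^{-1}\zeta)=h^{-1}D_j\zeta+\zeta D_jh^{-1}-\int p_j(y)\,\delta_yh^{-1}\,\delta_y\zeta\,dy .$$
We bound the three terms in $L^2$.

* The first is at most $C\min\{1,(4^jt)^{-5/8}\}\|\zeta\|_{[t],2}$.
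* For the second, Taylor's formula gives $|D_jh^{-1}|\lesssim_K|D_jY|+2^{-j}$. Also $\|D_jY\|_{L^6}\le C\|D_j\bar Y\|_{L^6}$ and $\|\zeta\|_{L^3}\le C\|\zeta\|_{3/5,2}$.
* The third is $\lesssim_K2^{-j}\|\zeta\|_{3/5,2}$.

Since $\|\zeta\|_{3/5,2}\le Ct^{-3/10}\|\zeta\|_{[t],2}$, the second assertion follows. ∎

*Proof of Proposition 3.5.* Start (2.2) from $f\sim\nu$, independent of the noise, and evaluate all fields at time $1$.

**Step 1: expansion on a shell.** The kernel of $\phi\mapsto\phi_{(j)}$ has integral zero. So the following identities hold up to errors that are $\lesssim_K2^{-5j/4}$ in $L^\infty$:
$$(h^{-1})_{(j)}=-3h^{-1}\bar Y_{(j)},\qquad\Gamma_{(j)}=3hX\bar Y_{(j)},\qquad\psi_{(j)}=0,$$
$$\big(h^{-1}(\psi+\Gamma)\big)_{(j)}=(h^{-1})_{(j)}(\psi+\Gamma)+h^{-1}(\psi+\Gamma)_{(j)} .$$
The first and the last follow by expanding increments of functions in $\mathcal C^{0.99}$. The second follows from (A.1), and the third from Lemma B.2. Recall that $u=Z+v$ with $v=h^{-1}(\psi+\Gamma)-X$. We conclude that
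$$\|v\|_{1/3}+2^{5j/4}\big\|u_{(j)}-Z_{(j)}+X_{(j)}+3v\bar Y_{(j)}\big\|_{L^\infty}\tag{5.2}$$
has moments of all orders, uniformly in $j$ and $\delta$. By Fatou's lemma this remains true for $\delta=0$. From now on $\delta=0$, so that $u\sim\nu$.

We have $DG_j=3(gu_{(j)}^2)_{(j)}$ and $\mathbb EZ_{(j)}(x)^4\le C4^j$. Together with (5.2) this proves the gradient bound.

Expanding the cube and using (5.2) and Proposition 2.1, we find
$$G_j(u)=I_j-3\int gZ_{(j)}^2X_{(j)}-9\int gvZ_{(j)}^2\bar Y_{(j)}+o_{L^2}(1),\qquad I_j=\int gZ_{(j)}^3 .\tag{5.3}$$
The $I_j$ are centred, and they are independent because they involve disjoint sets of modes of $Z$. For large $j$ we have $\int gZ_{(j)}=0$, so $I_j$ lies in the third chaos. Its variance is a sum of $O(2^{6j})$ terms of size $O(2^{-6j})$, and is therefore bounded.

**Step 2: the two cross terms.** Write $X_{(j)}=H_j\star Z_3$ and $\bar Y_{(j)}=H_j\star Z_2$, where $\star$ is space-time convolution. Let $C_j(z)=\mathbb E[Z_{(j)}(z)Z(0)]$. Then $|C_j|\le C2^j$. The measures $4^j|H_j|$ have bounded mass and concentrate at the origin.

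Put $a_j=\mathbb EZ_{(j)}^2$ and $\kappa_j=2\int H_jC_j^2$, and let $\diamond$ denote the Wick product. The product formula gives
$$Z_{(j)}^2X_{(j)}=a_jX_{(j)}+Z_{(j)}^{\diamond2}\diamond X_{(j)}+6Z_{(j)}\diamond\big((H_jC_j)\star Z_2\big)+6(H_jC_j^2)\star Z,$$
$$Z_{(j)}^2\bar Y_{(j)}=a_j\bar Y_{(j)}+Z_{(j)}^{\diamond2}\diamond\bar Y_{(j)}+4Z_{(j)}\diamond\big((H_jC_j)\star Z\big)+\kappa_j .$$
In Fourier variables,
$$\kappa_j=2\lambda^2\sum_{k_1+k_2+k_3=0}\frac{\prod_{i=1}^3\chi(2^{-j}|k_i|)}{\langle k_1\rangle^2\langle k_2\rangle^2\sum_{i=1}^3\langle k_i\rangle^2}.$$
This is a Riemann sum, and it converges to some $\kappa>0$.

Fix a frequency $k_0$. In both lines, the first term has zero coefficient at $k_0$ for large $j$. For stationary fields $A,B$ in homogeneous chaoses we have
$$\mathsf S_{A\diamond B}(k_0)\le C\sum_k\mathsf S_A(k)\,\mathsf S_B(k_0-k),$$
because symmetrization does not increase the $L^2$-norm of a kernel. We apply this to the other terms.

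* We have $\mathsf S_{Z_{(j)}^{\diamond2}}\le C2^{-j}$, while $X_{(j)}$ and $\bar Y_{(j)}$ have bounded variance. So the second terms contribute $O(2^{-j})$.
* In the third terms only $|k|\sim2^j$ contributes, and $\|H_jC_j\|_{L^1}\le C2^{-j}$. By (2.3) they contribute $O(2^{-2j})$.

The map $z\mapsto Z(\cdot-z)(g)$ is bounded and continuous with values in $L^2(\mathbb P)$. It follows that
$$\int gZ_{(j)}^2X_{(j)}\to3\kappa Z(g)\quad\text{in }L^2.$$

By (2.3) and hypercontractivity, $Z_{(j)}^2\bar Y_{(j)}-\kappa$ is bounded in $L^q(\Omega\times\mathbb T^3)$ for every $q<\infty$. Each of its Fourier coefficients tends to zero in every $L^q(\mathbb P)$. Approximating $gv$ in $L^4(\Omega;L^2)$ by its Fourier truncations, we get
$$\int gvZ_{(j)}^2\bar Y_{(j)}\to\kappa\,v(g)\quad\text{in }L^2.$$
Insert both limits in (5.3) and use $u=Z+v$. ∎

## Appendix A: The transformed equation

We rederive the transformation of [JP23], with a frequency cutoff that keeps all bounds polynomial in $K$. Besides the usual paraproduct bounds, we use the following estimates [GIP15, CC18, JP23]. Let $f,f'\in\mathcal C^\alpha$ with $\alpha\in(0,1)$, let $g\in\mathcal C^\beta$, and let $g'\in\mathcal C^{\beta'}$.

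1. $\phi(f)-\phi'(f)\prec f\in\mathcal C^{2\alpha}$ for smooth $\phi$.
2. $(f\prec g)\circ g'-f(g\circ g')\in\mathcal C^{\alpha+\beta+\beta'}$ if $\beta+\beta'<0<\alpha+\beta+\beta'$.
3. $f\prec(f'\prec g)-(ff')\prec g\in\mathcal C^{\alpha+\beta}$.
4. If $f$ is also $\frac\alpha2$-Hölder in time, then $\mathscr L^{-1}(f\prec g)-f\prec\mathscr L^{-1}g\in\mathcal C^{\alpha+\beta+2-\varepsilon}$.

We write $O(\alpha^-)$ for a quantity whose $\mathcal C^{\alpha-\varepsilon'}$-norm is $\lesssim_K1$ on $[0,1]$. Here $\varepsilon'$ is a fixed multiple of $\varepsilon$, and $\varepsilon$ is so small that $\varepsilon'<1/100$ throughout.

Let $Y$ be $\bar Y$ minus its smooth projection onto frequencies below $CK^2$. Choose $C$ so that $\|Y\|_{L^\infty}\le1$ on $[-1,1]$, and put $h=e^{3Y}$. Every spatial derivative of $\bar Y-Y$ is $\lesssim_K1$. Hence $Y\circ Z_2-b$ and $|\nabla Y|^2-b$ are $O(0^-)$. For $\mathscr H=\mathscr L+3Z_2+9b$, the chain rule gives
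$$h\mathscr H(h^{-1}\phi)=\mathscr L\phi+6\nabla Y\cdot\nabla\phi+q\phi,$$
where
$$q=3\big(Z_2-(\partial_t-\Delta)Y\big)-9\big(|\nabla Y|^2-b\big)=O(0^-).$$

With $v=u-Z$, equation (2.2) becomes
$$\mathscr H(v+X)=3(Z_2X-3bZ)+9bX-3Zv^2-v^3+c(Z+v).$$
We have $Z_2X-3bZ=X\prec Z_2+O(-\frac12^-)$. Items 1–3 then give
$$h\big(3(Z_2X-3bZ)+9bX\big)=3(hX)\prec Z_2+18b\,hX+O(-\tfrac12^-).$$
Let $\Gamma$ solve $\mathscr L\Gamma=3(hX)\prec Z_2$ with $\Gamma(-1)=0$. Items 4 and 2 give
$$\Gamma=3(hX)\prec Y+O(\tfrac32^-),\qquad6\nabla Y\cdot\nabla\Gamma=18b\,hX+O(0^-).\tag{A.1}$$
The terms $18b\,hX$ therefore cancel in the equation for
$$\psi=h(v+X)-\Gamma .$$
The products $ZX$ and $ZX^2$ are $O(-\frac12^-)$, the latter by item 2. Also $h^{\pm1}$ and $\Gamma$ are $O(1^-)$. Substituting $v=h^{-1}(\psi+\Gamma)-X$, we obtain
$$\mathscr L\psi=-6\nabla Y\cdot\nabla\psi-h^{-2}\psi^3+B_2\psi^2+B_1\psi+B_0.\tag{A.2}$$
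The linearized equation is $\mathscr HJ=(c-6Zv-3v^2)J$. So $\zeta=hJg$ solves
$$\mathscr L\zeta=-6\nabla Y\cdot\nabla\zeta+B_3\zeta+B_4\psi\zeta-3v^2\zeta .\tag{A.3}$$
All coefficients $B_0,\dots,B_4$ are $O(-\frac12^-)$ and independent of $f$.

## Appendix B: Estimates on the remainder

For $p\in\{2,\infty\}$ and $0<\tau\le1$, set
$$\|\phi\|_{[\tau],p}=\|\phi\|_{L^p}+\tau^{5/8}\|\phi\|_{5/4,p}.$$
Then $\|\phi\|_{\alpha,p}\le C\tau^{-\alpha/2}\|\phi\|_{[\tau],p}$ for $0\le\alpha\le\frac54$. Moreover $\|\phi\phi'\|_{[\tau],p}\le C\|\phi\|_{[\tau],\infty}\|\phi'\|_{[\tau],p}$. On an interval $[s,s+\vartheta]\subset[0,1]$, put $|||\phi|||=\sup_{0<\tau\le\vartheta}\|\phi(s+\tau)\|_{[\tau],p}$.

**Lemma B.1.** *Let $\mathscr L\phi=-6\nabla Y\cdot\nabla\phi+\sum_iB_i\phi_i+f_0$ on $[s,s+\vartheta]$. Let $\mathcal R$ be the Duhamel integral from time $s$ of the right side without $f_0$. Then*
$$|||\mathcal R|||\lesssim_K\vartheta^{1/5}\Big(|||\phi|||+\sum_i\sup_{\tau\le\vartheta}\tau^{1/2}\|\phi_i(s+\tau)\|_{[\tau],p}\Big),$$
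$$|||\phi-\mathcal R|||\le C\|\phi(s)\|_{L^p}+C\vartheta\sup\|f_0\|_{L^p}.$$

*Proof.* The paraproduct bounds give
$$\|\nabla Y\cdot\nabla\phi\|_{-1/20,p}\lesssim_K\|\phi\|_{11/10,p},\qquad\|\phi_i\prec B_i\|_{-3/5,p}\lesssim_K\|\phi_i\|_{L^p},$$
$$\|\phi_i\circ B_i+\phi_i\succ B_i\|_{L^p}\lesssim_K\|\phi_i\|_{3/5,p}.$$
Insert these in the Duhamel integral and use the smoothing of the heat semigroup. With $\beta\in\{0,\frac58\}$, the resulting time integrals are
$$\tau^\beta\int_0^\tau(\tau-\sigma)^{-\beta}\Big((\tau-\sigma)^{-\frac1{40}}\sigma^{-\frac{11}{20}}+(\tau-\sigma)^{-\frac3{10}}\sigma^{-\frac12}+\sigma^{-\frac45}\Big)d\sigma\le C\tau^{1/5}.$$
This proves the first bound. The second is the standard estimate for the heat equation. ∎

The next bound is a form of coming down from infinity [MW17, MoW20, JP23]. We prove the precise version we need by the small-scale argument of [MoW20, CG25].

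**Lemma B.2.** *For $0<t\le1$ and every initial condition, $\|\psi(t)\|_{[t],\infty}\lesssim_Kt^{-1/2}$.*

*Proof.* Let $c_0$ be a small absolute constant, and let $\Lambda_0=CK^C$ with $C$ large. Take $s>0$ and $\Lambda\ge\max\{\|\psi(s)\|_{L^\infty},\Lambda_0\}$. For $\vartheta\le c_0\Lambda^{-2}$, Lemma B.1 and (A.2) show that $y=|||\psi|||$ satisfies
$$y\le C\Lambda+C\vartheta y^3+CK^C\vartheta^{1/5}\big(y+\vartheta^{1/2}(1+y+y^2)\big).$$
By continuity in $\vartheta$, we get
$$|||\psi|||\le C_1\Lambda\tag{B.1}$$
with an absolute constant $C_1$. We also get $\|\mathcal R\|_{L^\infty}\le\epsilon\Lambda$, where $\epsilon$ can be made as small as we wish by enlarging $\Lambda_0$.

The function $\tilde\psi=\psi-\mathcal R$ solves $\mathscr L\tilde\psi=-h^{-2}(\tilde\psi+\mathcal R)^3$. Let $c_1=e^{-6}/64$. Then $\pm(\Lambda-c_1\Lambda^3(t-s))$ are a supersolution and a subsolution on this interval. For small $\epsilon$ we conclude that
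$$\|\psi(s+c_0\Lambda^{-2})\|_{L^\infty}\le(1-c_0c_1/2)\Lambda .$$

Iterate this with $\Lambda^{(k)}=\max\{(1-c_0c_1/2)^k\Lambda,\Lambda_0\}$. As long as $\Lambda^{(k)}>\Lambda_0$, the $k$-th interval ends before time $s+C(\Lambda^{(k)})^{-2}$. Together with (B.1), and after letting $s\to0$, this gives
$$\|\psi(t)\|_{L^\infty}\le C(t^{-1/2}+\Lambda_0).$$
Finally, take $\Lambda$ to be a large multiple of $t^{-1/2}+\Lambda_0$, and apply (B.1) on $[t-c_0\Lambda^{-2},t]\subset[t/2,t]$. Since $t\Lambda^2\lesssim_K1$, the claim follows. ∎
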